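# Localization in minimal random fractal lattices without diagonal disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove eigenfunction localization on the minimal random fractal lattice, the tree grown by dielectric breakdown with $\eta=1$, i.e. by diffusion-limited aggregation. The only disorder is the shape of the tree. In every embedding dimension $D\ge2$, eigenfunctions decay exponentially outside a finite set of energies, with bounds independent of the system size. With all energies included, a particle started at a typical site stays near it for all times, and every infinite-volume limit has pure point spectrum. We also prove that the energy gap seen in simulations around the center of the spectrum closes in the thermodynamic limit.

## I. Introduction

Disorder can confine a quantum particle through interference alone [1]. Proofs of this effect are hardest when the disorder takes finitely many values. For independent two-valued potentials the basic results are those of Refs. [2,3]. A lattice with no potential and a random shape is harder still, because its disorder is discrete and may also be correlated.

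Kosior and Sacha [4] studied such a system: random fractal lattices (RFLs) generated by the dielectric breakdown model [5]. At $\eta=1$ this model is the bond version of diffusion-limited aggregation (DLA) [6]. Diagonalizing planar lattices, they found localization on minimal, loop-free RFLs, which weakened as links were added. They also found degenerate states on a few sites, called superlocalization resonances, and a gap around $E=0$ that appeared to survive in large systems. Utesov *et al.* [7] recently simulated related aggregates with loops. They report localization in two dimensions and some critical states in dense three-dimensional aggregates. Both studies are numerical.

Rigorous localization results on trees use independent on-site potentials [8,9] or radial symmetry [10]. For quantum percolation on regular trees just above threshold, absolutely continuous spectrum was recently excluded, without a proof of pure point spectrum [11]. Finitely supported eigenstates are well understood [12–14], but they say nothing about the remaining states. None of these results gives localization on a DLA tree. Little is known even about the geometry of DLA; a linear lower bound on its boundary is recent [15].

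In the present paper we prove localization on the minimal RFL with $\eta=1$, in every embedding dimension and with no assumption on its Hausdorff or spectral dimension. We show that the growth leaves independent two-state defects near every long path, and that these defects suffice.

Several tools are borrowed. Bounding matrix products by a spectral gap of a unitary representation goes back to Furstenberg [16]. It was used for two-valued potentials in Ref. [17] and for non-stationary products in Ref. [18]. Unique continuation was brought into such problems in Ref. [3]. The comparison of two distant boxes follows Ref. [19], and the integer determinant bound is Lück's [20].

Section II describes the lattices and constructs the defects. Section III proves exponential localization and the closing of the gap. Section IV treats quantum evolution at all energies, and Section V concludes.

## II. Random fractal lattices

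### A. Growth rule

Fix $D\ge2$, $N$, and a box $\Omega\supset[-2N,2N]^D$ in $\mathbb Z^D$. For a cluster $A$, let $\phi_A$ be harmonic on $\Omega\setminus A$, zero on $A$, and one outside $\Omega$. Start from the origin. At each step choose a bond $(x,y)$ with $x\in A$, $y\notin A$, with probability proportional to $\phi_A(y)$. The site $y$ is *born* and is linked to its *parent* $x$.

Stopping at $N$ sites gives the tree $T_N$. This is the model of Ref. [5] with $\eta=1$; the simulations of Ref. [4] solve its Laplace equation approximately. Our bounds are uniform in $\Omega$, so they also hold for $\Omega\uparrow\mathbb Z^D$.

We use an equivalent description. Walkers are injected at unit rate along each bond entering $\Omega$ and perform instantaneous simple random walks. A walker is removed if it leaves $\Omega$. If it tries to step from $y$ onto an occupied site $x$, it sticks at $y$ with parent $x$. By reversibility this happens at rate $\phi_A(y)$.

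We write $d$ for the distance along links, and *lattice distance* for the maximum norm. Then
$$|\{y:d(x,y)\le r\}|\le(2r+1)^D. \tag{1}$$
Constants $c,C>0$ may change from line to line and never depend on $N$ or $\Omega$.

### B. Switches

A *switch* is a plaquette whose corners $w,w_1,w_2,w_3$, listed cyclically, are born in this order, such that:

- $w_1$ is a child of $w$, and $w_2$ is a child of $w_1$;
- the only lattice neighbors of $w_3$ born before it are $w$ and $w_2$;
- no site outside the plaquette has its parent among $w_1,w_2,w_3$.

We call $w$ the *base* and $\{w_1,w_2,w_3\}$ the *triple*. The *state* of the switch is the choice of the parent of $w_3$.

A base has at least three descendants, and a site of a triple at most two. So no base lies in a triple, and any site of a triple determines the base and then the plaquette. Hence triples are disjoint, and changing one state neither creates nor destroys a switch.

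Keep one switch for each base, the first to be completed. Let $W$ be the set of bases, and let the *skeleton* $S$ be $T_N$ without the kept triples. The probability of a growth history depends on the order of the sites but not on their parents. Therefore, **given everything else, the states of the kept switches are independent fair coins.**

A switch can be built inside a cube $[-\kappa,\kappa]^D$ so that later growth cannot destroy it. Use the second coordinate as height, and fill all layers except the top one, from the bottom up. Grow the bottom layer as a tree from its center. Link each higher site to the site below it, with the following exceptions in the first coordinate plane.

- *Switch* ($\kappa=3$). Link $(1,0)$ to $(0,0)$, $(0,2)$ to $(-1,2)$, and $(1,2)$ to $(2,2)$. Begin layer 1 with $(1,1)$ and then $(0,1)$.
- *Twin arms* ($\kappa=k+2$). For $1\le|i|\le k$, link $(i,0)$ and $(i,1)$ horizontally towards $i=0$. Two paths of $k$ sites then hang from $(0,0)$.

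We call these two structures *decorations*, with base $(0,0)$. All lattice neighbors of their hanging sites are occupied, so they are permanent.

### C. Growth of decorations

Start from any stage of the growth. Fix a rule that declares a site *watched* or not, depending only on the site and its line of ancestors. Assume that at most $n$ sites are watched initially or become watched without having a watched parent. A birth is *watched* if its parent is.

**Lemma 1.** Fix a decoration. There are $K_*,c,C$, independent of the initial stage and of the rule, such that the following event has probability at most $Ce^{-cn}$: $T_N$ contains $n$ further watched births, but no such decoration with base within distance $K_*$ of a watched site.

A decoration takes several births, and distant growth might screen it before it is finished. The proof shows that distant growth cannot detect a construction in progress.

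*Proof.* Since $n\le N$, we may take $N$ large.

*Plans.* A *plan* consists of a root $x$, an entrance $o$, births $y_1,y_2,\dots$ with prescribed parents, and self-avoiding paths from $o$ to each $y_i$ that avoid $x,y_1,\dots,y_{i-1}$. The births must build the decoration on a branch hanging from $x$. The union of the paths is the *territory* of the plan. We require it to lie within lattice distance $K+1$ of $x$, with $K$ fixed below. Each root then has boundedly many plans, and we can take $K_*=(2K+3)^D$.

Put $h=D(\kappa+1)+1$ and $K_0=h+\kappa+2$. Call a site *open* if no occupied site is within lattice distance $K_0$ of it. Let $y$ be a vacant neighbor of an occupied site $x$. Let $Y_j$ be the set reachable from $y$ in at most $j$ steps through vacant sites. We claim that if $o\in Y_j\setminus Y_{j-1}$ is open and $j\le K$, then some plan has root $x$, entrance $o$, and territory in $Y_j$.

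Take a shortest vacant path from $y$ to $o$. Let $B$ be the cube of radius $\kappa+1$ centered on this path, $h$ steps before $o$. It is vacant, lies in $Y_{j-1}$, and does not contain $y$. The first and last sites of the path in $B$ are distinct sites of the surface of $B$. This surface is 2-connected, so by Menger's theorem disjoint paths in it join these sites to the centers of two opposite faces.

Joining the two centers straight through $B$ gives a self-avoiding path from $y$ to $o$. Grow a stem along it, from $y$ to the first face center, supplying each birth along the rest of the path. Then fill the interior of $B$ from that face, supplying the births through the opposite face. This proves the claim.

*Typical histories.* Stop at the $n$th watched birth or at $N$ sites, whichever comes first. At most $2n$ sites are watched by then. "With high probability" will mean outside an event of probability $Ce^{-cn}$. Each such statement below is a Chernoff bound for successive trials or for a counting process.

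The *zone* is the set of sites within lattice distance $K+2$ of a watched site already present. Suppose a walker visits a zone site that has an occupied site within lattice distance $s$. With probability at least $(2D)^{-Ds}$ it sticks within $Ds$ steps and within lattice distance $s$. At most $2n(2K+2s+5)^D$ such births are possible. So with high probability there are at most $C_s(K+s)^Dn$ such visits, where $C_s$ does not depend on $K$.

Take $s=K_0$. At most $C'K^Dn$ walkers visit a non-open zone site. Each of them makes $K$ such visits with conditional probability at most $e^{-c'K}$. Here $C',c'$ do not depend on $K$. Fix $K$ so that $C'K^De^{-c'K}\le1/4$. With high probability:

(a) at most $n/2$ walkers make $K$ or more visits to non-open zone sites;

(b) there are at most $C_1n$ zone visits in total (take $s=K+2$).

Suppose (a) and (b) hold and $n$ watched births occur. Consider a watched birth $(x,y)$ by a walker not counted in (a). One of its first entrances into $Y_1,\dots,Y_K$ is at an open site. By the claim, this walker *serves* a plan: the root is watched, the territory is vacant, and the walker first meets the territory at the entrance. By (b), at least $n/4$ serving walkers make at most $4C_1$ zone visits each.

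*Selection.* Independently of the growth, mark each plan with probability $1/2$. *Select* a marked plan if no other marked plan has its root within lattice distance $2K+2$. Selected plans are disjoint.

Call a serving walker *clean* if its plan is selected and it visits no territory of another selected plan whose root is present and watched. For each of the $n/4$ walkers above, this is ensured by prescribing boundedly many marks. So the number of clean walkers, which is at most $n$, has conditional mean at least $2c_1n$ for some $c_1>0$. It is therefore at least $c_1n$ with conditional probability at least $c_1$.

It now suffices to fix the selection and to bound by $Ce^{-cn}$ the probability that (b) holds, $c_1n$ clean walkers arrive, and no plan is completed.

*Hidden births.* A *trial* of a selected plan begins whenever its root is present and watched, its territory is vacant, and no trial of it is running. A *direct arrival* is a walker that steps onto the entrance of a running trial without having tried to enter the territory of any running trial before.

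A walker at the entrance follows the next prescribed path and sticks to the prescribed parent with probability bounded below. So for a small constant $p$ we can label each direct arrival *special* with probability $p$, so that special walkers do exactly this, without changing the law of the growth. Special walkers arriving after completion of the plan are discarded. This changes the process only after a decoration has been built. A trial ends when a non-special walker tries to enter its territory.

Keep a record of the growth that omits special walkers and discloses their number only when their trial ends. Until then no other walker has tried to enter the territory, so the record does not depend on them. The rate of direct arrivals is also a function of the record. Define the *clock* of a trial as this rate integrated from its beginning.

Given the record up to the end of a trial with clock $t$, its number of special walkers is Poisson with mean $pt$. Hence each trial ending with clock at least $\delta$ has completed its plan with conditional probability at least some $f(p\delta)>0$.

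Under (b) there are at most $C_1n$ direct arrivals and at most $(C_1+2)n$ trials. For small $p$, with high probability at most $c_1n/4$ arrivals are special. Direct arrivals at clock values below $\delta$ have total integrated rate at most $\delta(C_1+2)n$. For small $\delta$, with high probability there are at most $c_1n/4$ of them.

Every clean walker is a direct arrival. So at least $c_1n/2$ trials end with clock at least $\delta$. The first $\lceil c_1n/2\rceil$ such trials all fail with probability at most $(1-f(p\delta))^{c_1n/2}$. ∎

### D. Switches along long paths

Let $R$ be a large constant depending only on $D$, and put $\rho=\lfloor\sqrt R\rfloor$. A site of $S$ is *good* if every site of $S$ within distance $4R$ of it is within distance $\rho$ of $W$. A path in $S$ is *poor* if fewer than half of its sites are good.

**Lemma 2.** The expected number of poor paths with $m$ sites is at most $CNe^{-cm}$.

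*Proof.* By (1) we may assume $m\ge40R$. Put $k=\lfloor m/(40R)\rfloor$ and $r=\lfloor\rho/4\rfloor$. A poor path contains $k$ sites that are not good, at mutual distances at least $20R$. Within $4R$ of each lies a site farther than $\rho$ from $W$. A path of length $2r$ in $S$ starts there, and it contains a line of $r$ successive descendants of some site $u_i$.

Watch the $u_i$ and their descendants up to generation $r$. There are at least $kr$ watched births. For large $R$ we have $3r+K_*\le\rho$, so no base is within $K_*$ of a watched site.

The lattice distances between consecutive $u_i$ sum to at most $CRk$. So there are at most $(CR)^{Dk}$ choices of relative positions. Fix one, together with the index of the first-born $u_i$ and the step of its birth. Lemma 1 applies from that step with $n=kr$. The expected number of tuples $(u_i)$ is thus at most
$$CNk\,(CR)^{Dk}e^{-ckr}\le CNe^{-k}$$
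for large $R$. By (1), each tuple arises from at most $(Cm)^{2D}$ paths. ∎

## III. Localization properties

The Hamiltonian is $(H\psi)(x)=-\sum_{y\text{ linked to }x}\psi(y)$. Eigenvalues can be highly degenerate, so we use the eigenprojections $P_E$ and the correlator
$$Q_J(x,y)=\sum_{E\in J}|P_E(x,y)|.$$
A simple eigenvalue contributes $|\psi_E(x)\psi_E(y)|$.

**Theorem 1.** There is a finite set $\mathcal E\subset\mathbb R$, depending only on $D$, with the following property. For every compact $J\subset\mathbb R\setminus\mathcal E$ there are $\gamma,C>0$ such that, for all $N$ and $L_0$, a uniformly chosen site $x$ of $T_N$ satisfies
$$Q_J(x,y)\le e^{-\gamma d(x,y)}\qquad\text{for all }y\text{ with }d(x,y)\ge L_0$$
with probability at least $1-C\exp(-L_0^{1/(11D)})$.

Until the last step of the proof we condition on everything except the states. Constants may depend on $J$, and $J'$ denotes a compact neighborhood of $J$ disjoint from $\mathcal E$.

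### A. Unique continuation

A triple hangs from its base either as two paths of one and two sites, or as one path of three. Eliminating it at energy $E$ produces a potential at the base:
$$v_0=\frac1E+\frac E{E^2-1},\qquad v_1=\frac{E^2-1}{E(E^2-2)},\qquad v_0-v_1=\frac{E^4-3E^2+1}{E(E^2-1)(E^2-2)}.$$
We put the zeros and poles of $v_0-v_1$ into $\mathcal E$. On $J'$ the potentials are then bounded and their difference is bounded away from zero.

For a subtree $\Gamma\subset S$, write $h_\Gamma$ for its hopping operator plus these potentials. Most switches lie on side branches, where a node of the wavefunction could hide them. The next lemma shows that they cannot all be hidden.

**Lemma 3.** The finite set $\mathcal E$ can be chosen so that the following holds. Let $u\in\Gamma$. Suppose every site of $\Gamma$ at distance between $\rho+1$ and $R$ from $u$ is within $\rho$ of $W\cap\Gamma$. Then for $E\in J'$,
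$$\delta_u=(h_\Gamma-E)f+\sum_wc_w\delta_w. \tag{2}$$
Here $f$ is supported within distance $R$ of $u$, the sum runs over bases within distance $R+1$, and $f,c_w$ are uniformly bounded.

*Proof.* The potentials can be absorbed into the $c_w$, so we omit them. Work over the field $\mathbb Q(E)$ of rational functions, and root $\Gamma$ at $u$. If (2) has no solution, duality gives a function $\psi$ on depths at most $R+1$ with $\psi(u)\ne0$. It vanishes on $W$ and solves the Schrödinger equation at depths at most $R$.

Every connected component of $\{\psi\ne0\}$ reaches depth $R+1$, since the indeterminate $E$ is not an eigenvalue of a finite tree. Call a site *alive* if a descending path of nonzero values leads from it to depth $R+1$. The root is alive, and so is any nonzero child of a zero.

Take an alive site at depth $t\le R-2\rho-2$, and go $\rho+1$ steps down its path. From there walk to a base at distance at most $\rho$. The first zero $z$ on this walk lies off the path, has a nonzero parent, and has depth at most $t+2\rho+1$. The equation at $z$ forces a nonzero child, which is alive.

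So the original site has two alive descendants at depth $t+2\rho+2$. Iterating gives $2^{\lfloor R/(2\rho+2)\rfloor}\le(2R+1)^D$, which is false for large $R$.

Thus (2) is solvable over $\mathbb Q(E)$. There are only finitely many marked balls of radius $R+1$. Choose one solution for each, and add all its poles to $\mathcal E$. ∎

Enlarging $\mathcal E$, we take it to be the set of real roots of a nonzero integer polynomial.

### B. Transfer matrices

Let $\Lambda$ be a ball in $S$. Let $H_\Lambda$ be the Hamiltonian of $\Lambda$ together with its triples, $|\Lambda|$ its number of sites, and $G=(H_\Lambda-E)^{-1}$.

Take a path $s_1,\dots,s_m$ in $\Lambda$. Eliminating everything off the path turns the Schrödinger equation into
$$\psi_{k+1}+\psi_{k-1}=V_k\psi_k,\qquad V_k=-E-\sum_uG_u(u,u).$$
The sum is over the side branches at $s_k$, with roots $u$ and Green's functions $G_u$. This is defined for all but finitely many $E$. The $V_k$ are independent, but they need not be bounded or identically distributed.

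Let $V_k^M$ be the point of $[-M,M]$ nearest to $V_k$, and set
$$g^M=A_m\cdots A_1,\qquad A_k=\begin{pmatrix}V_k^M&-1\\1&0\end{pmatrix}.$$

**Lemma 4.** There are $M_0,c,C$ such that, for every path that is not poor, all but finitely many $E\in J'$, all $M\in[M_0,\infty]$ and all $a,b\in SL_2(\mathbb R)$,
$$\mathbb E\,\|a\,g^Mb\|^{-1}\le Ce^{-cm}.$$

*Proof.* If $s_k$ is at least $5R$ steps from both ends of the path, its $5R$-neighborhood in $S$ lies in $\Lambda$. For large $m$ we can therefore choose $cm$ disjoint blocks $\{s_i:|i-k|\le R+2\}$ centered at good sites of this kind. Lemma 3 applies to $\Lambda$ at $s_k$ and $s_{k+1}$, and to each side branch of the block at its root.

A block *owns* the boundedly many switches whose bases lie on it, or on its side branches within distance $R+2$ of the path. Condition on all switches not owned by a block.

*A non-resonant configuration.* In a given block, choose the states that maximize $\prod_\Gamma|\det(h_\Gamma-E)|$ over its side branches $\Gamma\subset S$. Changing the state at $w$ changes the potential by $\Delta_w=\pm(v_0-v_1)$. Comparing with one and with two such changes gives
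$$|1+\Delta_wG_u(w,w)|\le1,\qquad|\Delta_w\Delta_{w'}|\,G_u(w,w')^2\le2\quad(w\neq w').$$
So $G_u$ is bounded between owned bases. Applying $G_u$ to (2) bounds first $G_u(w,u)$ and then $G_u(u,u)$. Hence $|V_i|\le M_0-1$ throughout the block, for a constant $M_0$.

Let $i(w)$ be the index where the branch of $w$ meets the path. Put $\alpha_w=G_u(w,u)$, or $\alpha_w=1$ if $w$ lies on the path. For $w$ off the path, changing its state shifts $V_{i(w)}$ by $\Delta_w\alpha_w^2/(1+\Delta_wG_u(w,w))$. For $w$ on the path, the shift is $\Delta_w$. Since $\alpha_w$ is bounded and $M\ge M_0$, in both cases $V^M_{i(w)}$ shifts by at least $c\alpha_w^2$ in modulus.

*Two effective switches.* A solution of the recursion on the block extends to the side branches, with $\psi(w)=\alpha_w\psi_{i(w)}$. Pairing it with (2) at $s_k$ and $s_{k+1}$ gives
$$|\psi_k|+|\psi_{k+1}|\le C\max_w|\alpha_w\psi_{i(w)}|.$$
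The norms of $(\psi_{i+1},\psi_i)$ are comparable throughout the block. So some $w$ has $|\alpha_w|\ge c$.

Apply the inequality again to the solution $\psi$ with $\psi_{i(w)}=0$ and $\psi_{i(w)+1}=1$. This gives $w'$ with $|\alpha_{w'}|\ge c$ and $|\psi_{i(w')}|\ge c$. Let $\psi'$ be the analogous solution for $w'$. Constancy of the Wronskian gives $\psi'_{i(w)}=-\psi_{i(w')}$.

Changing the state at $w$ or at $w'$ multiplies the transfer matrix of the block on the right by a matrix $t$ or $t'$. In the basis formed by the initial data of $\psi$ and $\psi'$,
$$t=\begin{pmatrix}1&\nu\\0&1\end{pmatrix},\qquad t'=\begin{pmatrix}1&0\\\nu'&1\end{pmatrix},\qquad|\nu|,|\nu'|\ge c.$$

*Spectral gap.* Let $\pi(g)F=F\circ g^{-1}$, a unitary representation on $L^2(\mathbb R^2)$. In the basis above let $Y=\{|\xi_1|<|\xi_2|\}$. For a bounded integer $j$, the sets $Y,t^jY,t^{2j}Y$ are disjoint.

Suppose $\|F\|=1$, and both $\pi(t)$ and $\pi(t')$ move $F$ by at most $\epsilon$. Then $\|F1_Y\|\le3^{-1/2}+2j\epsilon$. Using $t'$, the same holds for the complement of $Y$. Thus $1\le2(3^{-1/2}+2j\epsilon)^2$, which forces $\epsilon\ge c$. Consequently $\|1+\pi(t)+\pi(t')\|\le3-c$.

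The three configurations involved have equal probability, bounded below. So the average of $\pi$ over each block has norm at most $1-c$, and independence gives $\|\mathbb E\,\pi(ag^Mb)\|\le e^{-cm}$. Finally, for the normalized Gaussian $F\propto e^{-|\xi|^2/2}$,
$$\langle F,\pi(g)F\rangle=\frac2{\|g\|+\|g\|^{-1}}\ge\|g\|^{-1}.\qquad∎$$

### C. Analysis of energy levels

The probability of finding a level near a given energy need not be small, because of the superlocalization resonances. We show that it is small for all other levels.

Let $\Lambda$ have radius $L$, and put
$$\ell=\lfloor L^{1/(10D)}\rfloor,\qquad\varepsilon=e^{-\sqrt L}.$$
Call $\Lambda$ *regular* if it contains no poor path with $\ell$ or more sites. Call an eigenvalue $\lambda$ of $H_\Lambda$ *long-ranged* if its projection satisfies $P^\Lambda_\lambda(u,u')\ne0$ for some $u,u'$ with $d(u,u')>L/2$.

**Lemma 5.** Let $\Lambda$ be regular and $E_0\in\mathbb R$. The probability that $H_\Lambda$ has a long-ranged eigenvalue $\lambda\in J$ with $|\lambda-E_0|\le\varepsilon$ is at most $Ce^{-c\ell}$.

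*Proof.* We may take $L$ large. Suppose such a $\lambda$ exists. Put $n=(2\ell+21)^D$ and $\tau=e^{-n^3}$. Split $U=\{u:P^\Lambda_\lambda(u,u)\ge\tau^2\}$ into clusters by joining sites at distance at most 2.

*Some cluster has more than $n$ sites.* Suppose not. Clusters then have diameter at most $2n\le L/2$. As $\lambda$ is long-ranged, its eigenspace is not spanned by eigenvectors supported in single clusters. Take a unit eigenvector $\psi$ orthogonal to all of those.

Outside $U$ we have $|\psi|<\tau$. Let $Z$ be the cluster containing a maximum of $|\psi|$, and let $f=\psi1_Z$. Then $\|f\|^2\ge1/|\Lambda|$. The vector $(H_\Lambda-\lambda)f$ can be written in terms of values of $\psi$ outside $Z$ and within distance 2 of it. Its norm is therefore at most $C\tau\sqrt n$.

Consider the integer matrix on $\mathbb R^Z$
$$\Xi=\sum_{k=1}^n1_ZH_\Lambda^k1_{Z^c}H_\Lambda^k1_Z.$$
It is positive semidefinite with norm at most $e^{Cn}$. The product of its nonzero eigenvalues is a positive integer, so each of them is at least $e^{-Cn^2}$.

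If $\xi\in\ker\Xi$, then $\xi,H_\Lambda\xi,\dots,H_\Lambda^n\xi$ are supported in $Z$. They are linearly dependent, so all higher powers are supported in $Z$ too. Thus $\ker\Xi$ is spanned by eigenvectors of $H_\Lambda$ supported in $Z$, and $f$ is orthogonal to it. Hence
$$\frac{e^{-Cn^2}}{|\Lambda|}\le\langle f,\Xi f\rangle=\sum_{k=1}^n\|1_{Z^c}(H_\Lambda^k-\lambda^k)f\|^2\le e^{Cn}\tau^2,$$
which is false for large $L$.

*A path carrying an eigenvector.* By (1), the large cluster has two sites more than $\ell+10$ apart. Every link of the path between them has an endpoint in $U$. Trimming gives a path $s_1,\dots,s_m$ in the skeleton, with $m\in\{\ell,\ell+1\}$ and both ends in $U$.

Project a standard Gaussian vector onto the eigenspace. With probability at least $1/2$, the result has norm at most $2|\Lambda|^{1/2}$ and modulus at least $\tau/(4m)$ at all path sites in $U$. So there is a unit eigenvector $\psi$ whose values $\psi_k=\psi(s_k)$ have modulus at least $\tau^2$ at both ends, and at one of any two consecutive sites. Set $\psi_0=\psi_{m+1}=0$.

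Put $\mu=\tau^{-4m}$ and $\beta=\mu^{-10}$. For some $\sigma\in\{\beta,\beta^2,\dots,\beta^{m+1}\}$, no $|\psi_k|$ lies in $[\beta\sigma,\sigma)$. Call $k$ *large* if $|\psi_k|\ge\sigma$, and *small* otherwise. Since $\log(1/\beta\sigma^2)=O(\ell^{3D+2})=O(L^{2/5})$,
$$\varepsilon|\Lambda|=o(\beta\sigma^2). \tag{3}$$

*Changing the energy.* At least half of the energies $E\in[E_0-\varepsilon,E_0+\varepsilon]$ are at distance at least $\varepsilon/(2|\Lambda|)$ from the spectra of all side branches. Fix such an $E$.

Let $\tilde\psi$ be the restriction of $\psi$ to a side branch at $s_k$ with root $u$. Then
$$\tilde\psi=\psi_kG_u\delta_u+(\lambda-E)G_u\tilde\psi .$$
This gives $\|\psi_kG_u\delta_u\|\le C|\Lambda|$. Evaluating the same identity at $u$, for large $k$, gives $\psi(u)=\psi_kG_u(u,u)+O(\varepsilon|\Lambda|/\sigma)$. By (3),
$$|V_k\psi_k-\psi_{k-1}-\psi_{k+1}|\le\beta\sigma\qquad(k\text{ large}).$$
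In particular, the cutoff $M=3/\sigma$ does not alter $V_k$ at large $k$.

*Removing the nodes.* Set $\chi_k=0$ at small $k$ and at $k=0,m+1$. On each run of large indices let $\chi$ be a multiple of $\psi$. Choose the multiples so that $\chi_1=\psi_1$ and $\chi_{k+1}=-\chi_{k-1}$ at each small $k$. Their moduli lie between $\tau^{2m}$ and $\tau^{-2m}$.

The vectors $X_k=(\chi_{k+1},\chi_k)$ then satisfy
$$\mu^{-1}\le|X_k|\le\mu,\qquad|A_kX_{k-1}-X_k|\le\mu\beta\sigma .$$
At small $k$ the error is zero, whatever the value of $V_k^M$.

Let $F_k\in SL_2(\mathbb R)$ have columns $X_k$ and $X_k^\perp/|X_k|^2$. The matrix $F_k^{-1}A_kF_{k-1}$ has first column $(1,0)+O(\mu^2\beta\sigma)$ and upper right entry $O(\mu^2/\sigma)$. Its determinant is one, so its last entry is $1+O(\mu^4\beta)$.

Conjugate by $\Theta=\operatorname{diag}(\theta^{1/2},\theta^{-1/2})$ with $\theta=\sigma\mu^{-5}$. Each of these matrices becomes $1+O(\mu^{-3})$, and therefore
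$$\|\Theta F_m^{-1}g^MF_0\Theta^{-1}\|\le2 .$$
Here $F_0$ is diagonal, and $F_m$ is diagonal up to a rotation by $\pi/2$. After rounding, $\|ag^Mb\|\le8$ for diagonal $a,b\in SL_2(\mathbb R)$ whose entries are powers of two in $[e^{-\sqrt L},e^{\sqrt L}]$. These matrices do not depend on $E$.

*Counting.* There are at most $L^C$ choices of the path, $\sigma$, $a$ and $b$. For one of them, $\|ag^Mb\|\le8$ holds on half of the energy interval. By Lemma 4, Fubini's theorem and Markov's inequality, each choice does so with probability at most $Ce^{-c\ell}$. ∎

### D. Proof of Theorem 1

Let $x,y\in S$ be far apart and $L=\lfloor d(x,y)/3\rfloor$. Suppose the balls $\Lambda_x,\Lambda_y$ of radius $L$ around them are regular. They are disjoint, so their states are independent.

Call $E$ *resonant for $x$* if it is within $\varepsilon/2$ of a long-ranged eigenvalue of $H_{\Lambda_x}$, and likewise for $y$. Condition on $\Lambda_y$, and apply Lemma 5, with $J'$ in place of $J$, at each eigenvalue of $H_{\Lambda_y}$. Outside probability $Ce^{-c\ell}$, no $E\in J$ is resonant for both.

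Let $z\in\Lambda_x$ be at distance $L$ from $x$. Only long-ranged eigenvalues contribute to
$$G(x,z;E)=\sum_\lambda\frac{P^{\Lambda_x}_\lambda(x,z)}{\lambda-E},\qquad\sum_\lambda|P^{\Lambda_x}_\lambda(x,z)|\le1 .$$
Suppose $|G(x,z;E)|\ge\delta:=e^{-\gamma_1L}$ at some non-resonant $E\in J$. The derivative is at most $16/\varepsilon^2$ nearby. So $|G(x,z)|\ge\delta/2$ on an interval of length $\delta\varepsilon^2/16$. At least half of this interval is at distance at least $\zeta=\delta\varepsilon^2/(100|\Lambda_x|)$ from the spectrum.

Take the path from $x$ to $z$. By Cramer's rule, the entries of $G(x,z)\,g^\infty$ are, up to sign,
$$1,\qquad G(x,x),\qquad G(z,z),\qquad G(x,x)G(z,z)-G(x,z)^2 .$$
Hence $\|g^\infty\|^{-1}\ge c\zeta^2\delta$ on that half, and
$$\int_{J'}\|g^\infty(E)\|^{-1}dE\ge c\,\delta^4\varepsilon^6|\Lambda_x|^{-2}.$$
By Lemma 4 this has probability at most $Ce^{-cL}$ if $\gamma_1$ is small. Excluding these events for all $z$, in both balls, we have $|G(x,z;E)|\le\delta$ at every $E\in J$ not resonant for $x$, and similarly for $y$.

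Let $E\in J$ be an eigenvalue of $H$ that is not resonant for $x$, and put $\psi=P_E\delta_y$. On $\Lambda_x$,
$$(H_{\Lambda_x}-E)\psi=\sum\psi(z')\delta_z,$$
summed over the links $(z,z')$ of $S$ that leave the ball. Therefore
$$\psi(x)=\langle P_E^{\Lambda_x}\delta_x,\psi\rangle+\sum G(x,z;E)\,\psi(z').$$
If $P_E^{\Lambda_x}\delta_x$ is nonzero, it is supported within $L/2$ of $x$. It is then an eigenvector of $H$ with eigenvalue $E$, and it vanishes at $y$. So the first term is zero.

We obtain $|P_E(x,y)|\le\delta\sum|P_E(z',y)|$. Sum over these energies, using $\sum_E|P_E(z',y)|\le1$. Treat the remaining energies in the same way from $y$. The result is
$$Q_J(x,y)\le CL^De^{-\gamma_1L},$$
outside conditional probability $Ce^{-c\ell}$.

For $E\in J$, the values of an eigenvector on a triple are bounded multiples of its value at the base. So the bound extends to all sites of $T_N$.

By Lemma 2 and (1), the expected fraction of sites $x$ having an irregular ball of radius $L$ centered within distance $3L+9$ is at most $Ce^{-c\ell}$. Sum the failure probabilities over $y$, using (1), and over distances $d(x,y)\ge L_0$. This proves the theorem with any $\gamma<\gamma_1/3$. ∎

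### E. Energy gap and superlocalization resonances

**Theorem 2.** For each $k$, with probability at least $1-C_ke^{-c_kN}$, all the numbers $2\cos\frac{\pi j}{k+1}$, $1\le j\le k$, are eigenvalues of $H$ with eigenvectors supported on at most $2k$ sites. In particular, the smallest positive eigenvalue tends to zero in probability.

*Proof.* Apply Lemma 1 to twin arms, watching all sites, with $n=N-1$. Place an eigenvector of the $k$-site path on one arm and its negative on the other. Their contributions cancel at the base, so this is an eigenvector of $H$. For even $k$ the eigenvalues include $2\sin\frac{\pi}{2k+2}$, which is arbitrarily small. ∎

The gap reported in Ref. [4] is therefore a finite-size effect, and the superlocalization resonances become dense in $[-2,2]$.

## IV. Quantum evolution

We now include the exceptional energies.

**Theorem 3.** For every $D\ge2$,
$$\lim_{L\to\infty}\ \sup_N\ \mathbb E\,\frac1N\sum_x\ \sup_{t\in\mathbb R}\sum_{y:\,d(x,y)>L}|\langle y|e^{-iHt}|x\rangle|^2=0 .$$
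Moreover, $H$ almost surely has pure point spectrum on every subsequential local limit of $T_N$ seen from a uniformly chosen site.

*Proof.* Let $q$ be an integer polynomial whose real roots form $\mathcal E$. The integer matrix $q(H)$ has bounded norm, and the product of its nonzero eigenvalues is a nonzero integer. Eigenvalues of $H$ with $0<\operatorname{dist}(E,\mathcal E)<\delta$ satisfy $0<|q(E)|\le C\delta$. Their fraction is therefore at most $C/\log(1/\delta)$ for small $\delta$.

Split $|x\rangle$ into three spectral parts.

1. For energies at distance at least $\delta$ from $\mathcal E$, the amplitude at $y$ is at most $Q_J(x,y)$ at all times. By Theorem 1 and (1), the mean weight beyond distance $L$ tends to zero uniformly in $N$.
2. The part with $0<\operatorname{dist}(E,\mathcal E)<\delta$ has mean squared norm at most $C/\log(1/\delta)$.
3. For $E\in\mathcal E$, compare $P_E$ with $(1-(H-E)^2/C)^{\lfloor L/2\rfloor}$, which has range at most $L$. For a suitable $C$, their squared Hilbert–Schmidt distance, divided by $N$, is at most $C/\log(1/\delta)+e^{-c\delta^2(L-1)}$. This bounds the mean weight of $P_E|x\rangle$ beyond distance $L$.

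Letting $L\to\infty$ and then $\delta\to0$ proves the first claim.

For fixed $t$ and $L$, the weight beyond distance $L$ is a continuous function of the rooted graph. So the bound passes to local limits. By Wiener's theorem, the continuous spectral part of the initial state leaves every finite set in time average. Its expected squared norm is thus at most the bound for every $L$, and so it vanishes. Local limits are unimodular, and a property that holds almost surely at the root holds at every site [21]. ∎

## V. Conclusions

We have proved that the shape of the minimal RFL with $\eta=1$ localizes a quantum particle. Eigenfunctions decay exponentially outside finitely many energies, and wave packets remain confined with all energies included. This establishes the localization observed in Ref. [4] and extends it to every embedding dimension. It also shows that the apparent gap at $E=0$ does not persist.

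The proof does not cover $\eta\ne1$, because Lemma 1 uses independent walkers. It does not cover added links, because Section III uses the absence of loops. Whether the weakening of localization with added links is a transition or a crossover remains open. We have not determined $\mathcal E$ explicitly, and our constants give no realistic estimate of the localization length.

## References

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] R. Carmona, A. Klein and F. Martinelli, Commun. Math. Phys. **108**, 41 (1987).

[3] J. Bourgain and C. Kenig, Invent. Math. **161**, 389 (2005).

[4] A. Kosior and K. Sacha, Phys. Rev. B **95**, 104206 (2017); arXiv:1701.04274.

[5] L. Niemeyer, L. Pietronero and H. J. Wiesmann, Phys. Rev. Lett. **52**, 1033 (1984).

[6] T. A. Witten and L. M. Sander, Phys. Rev. Lett. **47**, 1400 (1981).

[7] O. I. Utesov, A. Andreanov, T. Bednarek, A. Siklitskaya and S. V. Koniakhin, arXiv:2604.07700.

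[8] M. Aizenman and S. Warzel, arXiv:math-ph/0607021.

[9] J. Breuer, arXiv:math/0609474.

[10] D. Damanik and S. Sukhtaiev, arXiv:1803.06037.

[11] S. Becker and I. Oltman, arXiv:2609.38017.

[12] S. Kirkpatrick and T. P. Eggarter, Phys. Rev. B **6**, 3598 (1972).

[13] J. Salez, arXiv:1609.09374.

[14] G. Veprev, arXiv:2606.17187.

[15] A. Dembo and M. Junge, arXiv:2610.37625.

[16] H. Furstenberg, Trans. Amer. Math. Soc. **108**, 377 (1963).

[17] C. Shubin, R. Vakilian and T. Wolff, Geom. Funct. Anal. **8**, 932 (1998).

[18] I. Goldsheid, arXiv:2008.11050.

[19] H. von Dreifus and A. Klein, Commun. Math. Phys. **124**, 285 (1989).

[20] W. Lück, Geom. Funct. Anal. **4**, 455 (1994).

[21] D. Aldous and R. Lyons, Electron. J. Probab. **12**, 1454 (2007).
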